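# Critical percolation of Ising spins in high dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** The plus spins of the nearest-neighbour Ising model on $\mathbb Z^d$ form a dependent site percolation model. For large $d$ and every inverse temperature $\beta\le \log d/(50d)$, including the critical one, we prove the triangle condition at its percolation threshold. We show that the transition is continuous and has the critical exponents of mean-field percolation.

## 1 Introduction

### 1.1 Plus clusters of the Ising model

Let $\beta\ge0$, $h\in\mathbb R$, and let $\Lambda\subset\mathbb Z^d$ be finite. The Ising measure with minus boundary condition gives a configuration $\sigma\in\{\pm1\}^{\mathbb Z^d}$ that equals $-1$ off $\Lambda$ the weight $\exp(\beta\sum_{x\sim y}\sigma_x\sigma_y+h\sum_x\sigma_x)$. The sums run over the bonds and sites meeting $\Lambda$. We study its limit as $\Lambda\uparrow\mathbb Z^d$, which for $h\neq0$ is the unique Gibbs state.

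Call $x$ *occupied* if $\sigma_x=+1$, and *vacant* otherwise. Let $\eta$ be the set of occupied sites, $\eta_x$ its indicator function, and $e(\eta)$ the number of bonds with both ends in $\eta$. Substituting $\sigma_x=2\eta_x-1$ shows that the weight is proportional to
$$z^{|\eta|}e^{\kappa e(\eta)},\qquad\text{where}\quad \kappa=4\beta,\quad z=e^{2h-4d\beta}.$$
We fix $\beta$ and write $\mathbb P_z$ for the infinite-volume measure. The case $\beta=0$ is independent site percolation.

We use the conventions of Heydenreich and Matzke [HM]. For $x\ne y$, we write $x\leftrightarrow y$ if some self-avoiding path from $x$ to $y$ has all its *inner* vertices occupied. Thus neighbours are always connected, and no site is connected to itself. Let $\mathscr C(x)=\{x\}\cup\{y\in\eta:x\leftrightarrow y\}$ and $\mathscr C=\mathscr C(0)$, and put
$$\tau_z(x)=\mathbb P_z(0\leftrightarrow x),\qquad \chi=\mathbb E_z|\mathscr C|,\qquad\theta=\mathbb P_z(|\mathscr C|=\infty).$$
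When the origin is occupied, $\mathscr C$ is its usual plus cluster. The percolation threshold is $h_c(\beta)=\inf\{h:\theta>0\}$, and $z_c$ is the corresponding value of $z$.

### 1.2 Main result

We write $*$ for convolution on $\mathbb Z^d$ and $\hat g(k)=\sum_xe^{ik\cdot x}g(x)$.

**Theorem 1.1 (The triangle condition).** *There are absolute constants $d_0$ and $C$ with the following property. Let*
$$d\ge d_0,\qquad 0\le\beta\le\frac{\log d}{50\,d},\tag{1.1}$$
*and put $\varepsilon=Ce^{48d\beta}/d$. Then, for all $0\le z<z_c$,*
$$(1-\varepsilon)(z_c-z)\le\hat\tau_z(0)^{-1}\le(1+\varepsilon)(z_c-z).\tag{1.2}$$
*Moreover, $z^2\sup_x(\tau_z*\tau_z*\tau_z)(x)\le C/d$ for all $0\le z\le z_c$.*

Under (1.1) we have $\varepsilon\le Cd^{-1/25}$. Taking $z=0$ in (1.2) gives
$$h_c(\beta)=2d\beta-\tfrac12\log(2d)+O(\varepsilon).$$
The critical inverse temperature of the Ising model is asymptotic to $1/(2d)$. So (1.1) covers the whole high-temperature regime, the critical temperature, and inverse temperatures larger than the critical one by a factor of order $\log d$.

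### 1.3 Consequences for the phase transition

For independent percolation, the triangle condition implies mean-field exponents [AN, BA]. Those proofs use the BK inequality, so the next theorem needs its own argument.

**Theorem 1.2 (Critical exponents).** *Assume (1.1) and let $m\ge1$ be an integer. Then*
$$\mathbb E_z|\mathscr C|^m\asymp(h_c-h)^{1-2m}\ \ (h\uparrow h_c),\qquad \theta\asymp h-h_c\ \ (h\downarrow h_c),\qquad \mathbb P_{z_c}(|\mathscr C|\ge n)\asymp n^{-1/2}\ \ (n\ge1),$$
*with constants depending only on $d$ and $m$. In particular, there is almost surely no infinite plus cluster at $h_c$.*

The susceptibility exponent and the order parameter exponent are thus $1$, while the volume exponent and the gap exponent are $2$.

One can also vary the temperature at a fixed field. Stochastic monotonicity is then not available, and it is not evident that there is only one transition.

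**Theorem 1.3 (The critical curve).** *If $\beta<\beta'$ both satisfy (1.1), then*
$$d(\beta'-\beta)\le h_c(\beta')-h_c(\beta)\le2d(\beta'-\beta).$$

Hence, within the range (1.1), cooling at a fixed field crosses the critical curve at most once. If it does so at $\beta_*$, Theorem 1.2 holds with $|\beta-\beta_*|$ in place of $|h-h_c|$.

### 1.4 Discussion of earlier work and of the proof

The rigorous study of Ising clusters goes back to Coniglio, Nappi, Peruggi and Russo [CNPR]. Higuchi [Hi] proved sharpness of the transition in the plane, and the method of Duminil-Copin, Raoufi and Tassion [DRT] gives sharpness for monotonic measures in general dimension. In high dimension, Aizenman, Bricmont and Lebowitz [ABL] showed that even the minority spins percolate, up to inverse temperatures of order $\log d/d$. It has long been predicted that correlations of short range do not change the exponents of percolation; see [CL]. To our knowledge, neither continuity at $h_c$ nor the value of any exponent was known for Ising clusters with $\beta>0$ and $d\ge3$.

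For product measures, the triangle condition was proved by Hara and Slade [HS] for bonds, with the improvement to $d\ge11$ in [FH], and by Heydenreich and Matzke [HM] for sites. The recent preprints [O] on the absence of critical percolation also concern product measures. Sakai's lace expansion [Sa] for the Ising model treats spin correlations, not connections by plus spins.

Our starting point is the central device of [HM]. They leave the endpoints of a connection unconstrained, cut the connection at a pivotal *site*, and remove the first cluster together with its boundary. This device suits the Ising model well. The boundary of a cluster is vacant, so it screens the interaction, and what lies beyond is stochastically smaller than the original measure. Their Cutting-point lemma therefore has a version for Ising spins (Lemma 2.4). A related inequality for disjoint spin clusters is due to van den Berg and Gandolfi [BG].

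The diagrammatic estimates of [HM] do not carry over, because the BK inequality is false for $\beta>0$. We therefore stop the expansion after its first inclusion–exclusion step, and apply it to the derivative in $z$. The outcome is
$$\partial_z\tau_z\approx\tau_z*\tau_z,$$
a differential form of the Ornstein–Zernike equation in [HM]. Working with such an inequality instead of a full expansion is in the spirit of [AN, DP, DMPS].

Two further steps complete the proof. We bound the remainder through the expected graph distance within a cluster, for which cutting at pivotal sites gives a closed inequality. As in [KN], the non-monotonicity of this distance is handled by a supremum over depleted systems. We then close the bootstrap by comparing $\hat\tau_z(k)$ with $\hat\tau_z(2k)$, which makes displacement bounds unnecessary.

The range (1.1) is optimal up to the constant. For $\beta\ge C\log d/d$ the contour expansion converges [LM], and $\theta$ jumps at $h=0$. We do not reach the end of the critical curve at $h=0$, which is the transition studied in [ABL]. We also do not prove a sharp infra-red bound or compute $d_0$.

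### 1.5 Outline of the paper

Section 2 derives the expansion, and Section 3 bounds its remainder by diagrams. Section 4 contains the bootstrap argument. Section 5 treats the critical exponents and the critical curve, and completes the proofs of the three theorems.

## 2 The expansion

From now on we assume (1.1) with $d_0$ large, and we take $z\in[0,1/d]$. Until Section 5, $C$ denotes an absolute constant that may change from line to line. Let $\delta$ be the indicator of the origin, $J(x)=\mathbf 1\{x\sim0\}$ and $D=J/2d$. Put
$$A=e^{2d\kappa}\le d^{4/25},\qquad\alpha=A^3/d\le\tfrac14,\qquad a=1+4\alpha\le2,\qquad\Gamma=\sum_{j\ge0}(\alpha D)^{*j}.$$
We note that $2d\kappa\le A$ and $\|\Gamma\|_1=(1-\alpha)^{-1}\le1+2\alpha$.

### 2.1 Basic tools

An *environment* is a finitely supported function $\mathbf z:\mathbb Z^d\to[0,A/d]$. It defines the measure
$$\mathbb P_{\mathbf z}(\eta)\propto e^{\kappa e(\eta)}\prod_{x\in\eta}z_x .$$
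We write $\tau_{\mathbf z}(y,x)=\mathbb P_{\mathbf z}(y\leftrightarrow x)$ and $\mathbf z^B=\mathbf z\mathbf 1_{B^c}$. The notation $\mathbf z\le z$ means that all entries are at most $z$. We use three standard facts; see [FV, Chapter 3].

- **Monotonicity.** The measure $\mathbb P_{\mathbf z}$ satisfies the FKG lattice condition. Expectations of increasing functions are non-decreasing in $\kappa$ and in each $z_x$. In particular, $\tau_{\mathbf z}(y,x)\le\tau_z(x-y)$ if $\mathbf z\le z$, and $\tau_{z\mathbf 1_\Lambda}(y,x)\uparrow\tau_z(x-y)$ as $\Lambda\uparrow\mathbb Z^d$.

- **Finite energy.** Let $n_v$ be the number of occupied neighbours of $v$. Given all other sites, $v$ is occupied with probability
$$p_v=\frac{z_ve^{\kappa n_v}}{1+z_ve^{\kappa n_v}}\in\Big[\frac{z_v}{1+z_v},\,Az_v\Big].\tag{2.1}$$

- **Conditioning.** If $\mathbf z\le1/d$, then fixing the states of some sites leaves an environment on the other sites. Each remaining $z_v$ is multiplied by a factor in $[1,A]$, which is $1$ unless $v$ is adjacent to a site fixed to be occupied.

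For a function $\varphi$ of the configuration, let
$$\nabla_v\varphi(\eta)=\varphi(\eta\cup\{v\})-\varphi(\eta\setminus\{v\}),\qquad I_v(\varphi)=\mathbb E_{\mathbf z}\big[(\nabla_v\varphi)^+;\eta_v=0\big].$$
With $\partial_u=\partial/\partial z_u$, we have $z_u\partial_u\mathbb E_{\mathbf z}\varphi=\mathrm{Cov}(\eta_u,\varphi)$. In the next two lemmas, $u$ and $v$ range over the support of $\mathbf z$.

The first lemma replaces Russo's formula. It is a dynamical form of Dobrushin-type covariance estimates [Fö]. It is important that parts (a) and (b) do not require $\varphi$ to be monotone.

**Lemma 2.1 (Covariance bounds).** *For every environment and every $\varphi$:*

(a) $\ \partial_u\mathbb E_{\mathbf z}\varphi\le A\sum_v\Gamma(u-v)I_v(\varphi)$.

(b) $\ \sum_uz_u\partial_u\mathbb E_{\mathbf z}\varphi\le(1-\alpha)^{-1}\sum_v\mathbb E_{\mathbf z}[p_v(\nabla_v\varphi)^+;\eta_v=0]$.

(c) *If $\varphi$ is increasing, then* $\mathrm{Cov}(\eta_u,\varphi)\ge\frac{z_u}{1+z_u}I_u(\varphi)$.

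*Proof.* Consider the heat-bath dynamics. Each site $w$ of the support is updated at rate one, and becomes occupied when a fresh uniform variable is smaller than $p_w$. Let $\mathcal L$ be the generator. For a function $\psi$, the function $g=\int_0^\infty(e^{t\mathcal L}\psi-\mathbb E_{\mathbf z}\psi)\,dt$ solves $-\mathcal Lg=\psi-\mathbb E_{\mathbf z}\psi$. Evaluating the Dirichlet form gives
$$\mathrm{Cov}(\psi,\varphi)=\sum_v\mathbb E_{\mathbf z}[p_v(1-p_v)\nabla_vg\,\nabla_v\varphi]=\sum_v\mathbb E_{\mathbf z}[p_v\nabla_vg\,\nabla_v\varphi;\eta_v=0].\tag{2.2}$$

Fix $v$ and $\eta$. Run the dynamics from $\eta\cup\{v\}$ and from $\eta\setminus\{v\}$, with the same clocks and uniform variables. The two chains satisfy $\eta^+_t\supseteq\eta_t^-$, and
$$\nabla_vg(\eta)=\int_0^\infty\mathbf E[\psi(\eta_t^+)-\psi(\eta^-_t)]\,dt.\tag{2.3}$$
Let $G_w$ be the expected total time during which they differ at $w$. For $\psi=\eta_u$, (2.3) reads $\nabla_vg=G_u$.

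One additional occupied neighbour increases $p_w$ by at most $\kappa Az_w$. Each disagreement at $w$ is either the initial one or is created by an update of $w$, and it lasts at least until the next update of $w$. Hence
$$\delta(w-v)\le G_w\le\delta(w-v)+\kappa Az_w\sum_{w'\sim w}G_{w'}.$$
Since $2d\kappa Az_w\le\alpha$, iteration gives $G_w\le\Gamma(w-v)$.

Insert this into (2.2) with $\psi=\eta_u$. Summing over $u$ gives (b). The bounds $G_w\ge\delta(w-v)$ and (2.1) give (c). For (a), it suffices to check that $p_vG_u\le Az_u\Gamma(u-v)$. This is clear for $u=v$. For $u\ne v$,
$$p_vG_u\le Az_v\,\kappa Az_u\,(J*\Gamma)(u-v)\le Az_u(\alpha D*\Gamma)(u-v)\le Az_u\Gamma(u-v).\qquad\square$$

Let $\rho(y,x)$ be the length of a shortest path realising $y\leftrightarrow x$, and set $\rho(y,x)=0$ if there is none. For connection events, Lemma 2.1(b) takes an almost exact form.

**Lemma 2.2 (Derivatives of connections).** *Let $\mathbf z\le1/d$, and let $\varphi$ be $\mathbf 1\{y\leftrightarrow x\}$ or $\rho(y,x)$. Then*
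$$\mathbb E_{\mathbf z}[n_v(\nabla_v\varphi)^+;\eta_v=0]\le4A\,I_v(\varphi)\qquad\text{and}\qquad\sum_uz_u\partial_u\mathbb E_{\mathbf z}\varphi\le a\sum_vz_vI_v(\varphi).$$

*Proof.* Put $W=(\nabla_v\varphi)^+$. Adding a site cannot lengthen an existing connection. So $W>0$ only if $v$ is *pivotal*, meaning that $y\leftrightarrow x$ holds in $\eta\cup\{v\}$ but not in $\eta\setminus\{v\}$.

In that case, fix a shortest path in $\eta\cup\{v\}$. It passes through $v$ and contains exactly two neighbours of $v$. Making any other neighbour $w$ vacant leaves $W$ unchanged. Moreover, $\mathbb P_{\mathbf z}(\eta)\le(A/d)\,\mathbb P_{\mathbf z}(\eta\setminus\{w\})$ for $w\in\eta$. Therefore
$$\mathbb E_{\mathbf z}[n_vW;\eta_v=0]\le2I_v+\sum_{w\sim v}\mathbb E_{\mathbf z}[W(\eta\setminus\{w\});\eta_w=1,\eta_v=0]\le(2+2A)I_v .$$

For the second claim, use $p_v\le z_v(1+\kappa An_v)$ in Lemma 2.1(b). The resulting constant is $(1+4\kappa A^2)/(1-\alpha)\le(1+2\alpha)/(1-\alpha)\le a$. $\square$

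### 2.2 Cutting at a pivotal site

For a set $S$, let $\langle S\rangle$ consist of $S$ and all neighbours of its sites. Note that $\langle\mathscr C(y)\rangle=\{y\}\cup\{x:y\leftrightarrow x\}$. For a finite set $K$, let $\mathscr C(K)=\bigcup_{x\in K}\mathscr C(x)$.

**Lemma 2.3 (Screening).** *Let $B=\langle\mathscr C(K)\rangle$. Under $\mathbb P_{\mathbf z}$, conditionally on $\mathscr C(K)$ and $\eta\cap B$, the set $\eta\setminus B$ has law $\mathbb P_{\mathbf z^B}$.*

*Proof.* The event $\{\mathscr C(K)=S\}$ is determined by $\eta\cap\langle S\rangle$, and it forces $\langle S\rangle\setminus S$ to be vacant. So no site outside $\langle S\rangle$ has an occupied neighbour in $\langle S\rangle$. $\square$

**Lemma 2.4 (Cutting-point lemma).** *Let $B=\langle\mathscr C(y)\rangle$. Then*
$$I_v(\mathbf 1\{y\leftrightarrow x\})=\mathbb E_{\mathbf z}\big[\mathbf 1\{y\leftrightarrow v,\ \eta_v=0,\ x\notin B\}\,\tau_{\mathbf z^B}(v,x)\big]\le\tau_{\mathbf z}(y,v)\,\tau_{\mathbf z}(v,x).\tag{2.4}$$
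*Moreover,*
$$I_v(\rho(y,x))\le\mathbb E_{\mathbf z}\big[\rho(y,v)\,\tau_{\mathbf z^B}(v,x)+\mathbf 1\{y\leftrightarrow v\}\,\mathbb E_{\mathbf z^B}\rho(v,x)\big].\tag{2.5}$$

*Proof.* We claim that a vacant site $v$ is pivotal if and only if $y\leftrightarrow v$, $x\notin B$, and $v\leftrightarrow x$ holds in $\eta\setminus B$.

These conditions are clearly sufficient. Conversely, let $v$ be vacant and pivotal. Then $x\notin B$, and there is a self-avoiding path from $y$ through $v$ to $x$ whose other inner vertices are occupied. If an inner vertex after $v$ were in $B$, then $y\leftrightarrow x$ would hold in $\eta$. This proves the claim.

The variables $\mathbf 1\{y\leftrightarrow v,\eta_v=0,x\notin B\}$ and $\rho(y,v)$ are determined by $\mathscr C(y)$ and $\eta\cap B$. So Lemma 2.3 gives the identity in (2.4), and monotonicity gives the inequality.

For pivotal $v$, the quantity $\nabla_v\rho(y,x)$ is at most $\rho(y,v)$ plus the value of $\rho(v,x)$ in $\eta\setminus B$. Lemma 2.3 then gives (2.5). $\square$

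### 2.3 The differential Ornstein–Zernike equation

Let $z_T=\sup\{z\in[0,1/d]:\hat\tau_z(0)<\infty\}$. We show in Section 5 that $z_T=z_c$. Define the remainder
$$R_z(x)=\sum_{u,v}\mathbb P_z(u,v\in\langle\mathscr C\rangle)\,r(u,v,x),$$
where
$$r(u,v,x)=\delta(x-u)\,\tau_z(x-v)+Az\sum_w\Gamma(u-w)\,\tau_z(w-v)\,\tau_z(x-w).$$
It is non-decreasing in $z$, and Proposition 3.3 shows that it is summable for $z<z_T$.

**Proposition 2.5 (The expansion).** *The function $z\mapsto1/\hat\tau_z(0)$ is $a$-Lipschitz on $[0,1/d]$. The map $z\mapsto\tau_z\in\ell^1(\mathbb Z^d)$ is locally Lipschitz on $[0,z_T)$. For almost every $z<z_T$, pointwise on $\mathbb Z^d$,*
$$(1-2A/d)\,\tau_z*\tau_z-R_z\le\partial_z\tau_z\le a\,\tau_z*\tau_z.\tag{2.6}$$

*Proof.* Let $\mathbf z=z\mathbf 1_\Lambda$. By Lemma 2.2 and (2.4),
$$\partial_z\tau_{\mathbf z}(y,x)\le a\sum_v\tau_{\mathbf z}(y,v)\tau_{\mathbf z}(v,x).\tag{2.7}$$
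Hence the reciprocal of $\max_y\sum_x\tau_{\mathbf z}(y,x)$ is $a$-Lipschitz in $z$. Letting $\Lambda\uparrow\mathbb Z^d$ proves the first claim.

For the lower bound, fix a set $B$ and raise the entries of $\mathbf z^B$ on $B\cap\Lambda$ linearly from $0$ to $z$. Lemma 2.1(a) and (2.4) bound the resulting increase of the connection probability. This gives
$$\mathbf 1\{x\notin B\}\,\tau_{\mathbf z^B}(v,x)\ge\tau_{\mathbf z}(v,x)-\sum_{u\in B}r(u,v,x).$$
Insert this into the identity in (2.4), with $y=0$. The event $\{0\leftrightarrow v\}$ does not depend on $\eta_v$, so (2.1) gives $\mathbb P_{\mathbf z}(0\leftrightarrow v,\eta_v=0)\ge(1-A/d)\tau_{\mathbf z}(0,v)$. The event $\{u,v\in\langle\mathscr C\rangle\}$ is increasing. Lemma 2.1(c) therefore yields
$$\partial_z\tau_{\mathbf z}(0,x)\ge\frac{1-A/d}{1+z}\sum_{v\in\Lambda}\tau_{\mathbf z}(0,v)\tau_{\mathbf z}(v,x)-R_z(x).\tag{2.8}$$

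Integrate (2.7) and (2.8) over an interval in $[0,z_T)$, and let $\Lambda\uparrow\mathbb Z^d$ by monotone convergence. The upper bound gives the Lipschitz property in $\ell^1$. Lebesgue's differentiation theorem then gives (2.6). $\square$

## 3 Diagrammatic bounds

Throughout this section, $z<z_T$. By (2.1) and the bound $\hat\tau_z(0)\ge2d$,
$$\frac z{1+z}\hat\tau_z(0)\le\chi\le1+Az\hat\tau_z(0)\le\frac{2A}d\hat\tau_z(0).\tag{3.1}$$

The remainder involves a three-point function, which for product measures is bounded by a tree graph. Here we bound it in two steps. Lemma 3.1 controls the cluster attached to an occupied path, and Lemma 3.2 controls the length of that path.

### 3.1 The cluster of an occupied set

**Lemma 3.1.** *If $\mathbf z\le z$ and $K$ is a subset of the support of $\mathbf z$, then*
$$\mathbb E_{\mathbf z}\big[|\mathscr C(K)|\ \big|\ K\subseteq\eta\big]\le5A^2\chi\,|K|.$$

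*Proof.* The function $\varphi=|\mathscr C(K)|$ does not depend on $\eta\cap K$. Conditioning on $K\subseteq\eta$ leaves an environment $\mathbf y$ on $K^c$ that agrees with $\mathbf z$ off $\langle K\rangle$. Multiply the entries of $\mathbf y$ on $\langle K\rangle\setminus K$ by $s\in[0,1]$. At $s=0$ we have $\varphi=|K|$ almost surely.

Let $B=\langle\mathscr C(K)\rangle$. For a vacant site $v\notin K$, the increment $\nabla_v\varphi$ vanishes unless $v\in B$. If $v\in B$, it equals the size of $\mathscr C(v)$ in $\eta\setminus B$. Since $B\supseteq\langle K\rangle$, all entries of the environment off $B$ are at most $z$. Lemma 2.3 and monotonicity thus give $I_v(\varphi)\le\chi$ for every $s$.

By Lemma 2.1(a), the derivative of the expectation of $\varphi$ with respect to $s$ is at most
$$2d|K|\cdot\frac Ad\cdot A\,\|\Gamma\|_1\,\chi\le4A^2\chi|K|.$$
Integrating over $s$ proves the claim. $\square$

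### 3.2 The length of a connection

Define non-negative summable functions by
$$L_z=J*\sum_{j\ge0}\frac1{j!}\Big(2a\int_0^z\tau_s\,ds\Big)^{*j},\qquad H_z=2a\int_0^zL_s*L_s\,ds,\qquad V_z=\delta+J+H_z.$$

**Lemma 3.2.** *If $\mathbf z\le z$, then $\mathbb E_{\mathbf z}\rho(y,x)\le V_z(x-y)$. Moreover, $\tau_z\le V_z$.*

*Proof.* Let $\ell_z(x)$ be the supremum of $\mathbb E_{\mathbf z}\rho(0,x)$ over all environments $\mathbf z\le z$ supported on at most $N$ sites. This class is closed under translations and under $\mathbf z\mapsto\mathbf z^B$. Also, $\ell_z\le(N+1)\tau_z$.

For $\mathbf z$ in this class, apply Lemma 2.2 and (2.5) to the environments $(s/z)\mathbf z$ with $0<s\le z$. At $s=0$, the expectation of $\rho(0,x)$ is $J(x)$. Integrating over $s$ and taking the supremum over $\mathbf z$ gives
$$\ell_z\le J+2a\int_0^z\tau_s*\ell_s\,ds.$$
We iterate this inequality. After $j$ steps, the term that still contains $\ell$ has $\ell^1$-norm at most $(N+1)\hat\tau_z(0)(2az\hat\tau_z(0))^j/j!$, which tends to zero. Convolutions commute, so the other terms sum to $L_z$. Thus $\ell_z\le L_z$ for every $N$.

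Since $\rho(0,x)\ge\mathbf 1\{0\leftrightarrow x\}$, it follows that $\tau_z\le L_z$. Finally,
$$L_z=J+2a\int_0^z\tau_s*L_s\,ds\le J+H_z.\qquad\square$$

### 3.3 The remainder

Our diagram is the sum of a triangle and a square:
$$\triangle_z=d^{-2}\sup_xV_z^{*3}(x)+d^{-3}\sup_xV_z^{*4}(x).$$

**Proposition 3.3 (Bound on the remainder).** $\ \|R_z\|_1\le CA^6\,\triangle_z\,\hat\tau_z(0)^2$.

*Proof.* Let $T(w)=\sum_y\mathbb P_z(0,w\in\langle\mathscr C(y)\rangle)$. Sum $R_z(x)$ over $x$, and use translation invariance, $\delta\le\Gamma$ and $\hat\tau_z(0)\ge2d$. This gives
$$\|R_z\|_1\le\frac{2A}d\,\hat\tau_z(0)\sum_wT(w)\,(\Gamma*\tau_z)(w).\tag{3.2}$$

To bound $T$, we may assume $z>0$. Let $\mathbf z=z\mathbf 1_\Lambda$. The set $\mathscr C(y)$ does not depend on $\eta_y$, so by (2.1) we may require $y\in\Lambda$ to be occupied, at the cost of a factor $2/z$. Then $\mathscr C(y)$ is a connected component of $\eta$ that meets both $\langle\{0\}\rangle$ and $\langle\{w\}\rangle$. Hence
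$$\sum_{y\in\Lambda}\mathbb P_{\mathbf z}(0,w\in\langle\mathscr C(y)\rangle)\le\frac2z\sum_{b\in\langle\{0\}\rangle}\ \sum_{b'\in\langle\{w\}\rangle}\mathbb E_{\mathbf z}\big[|\mathscr C(b)|;\ b\in\eta,\ b'\in\mathscr C(b)\big].\tag{3.3}$$

Order the self-avoiding paths from $b$ to $b'$ by length, breaking ties in a fixed way. Let $\gamma$ be the first path whose vertices are all occupied; it consists of one vertex if $b=b'$. For a fixed path $\pi$, the event $\{\gamma=\pi\}$ is the intersection of $\{\pi\subseteq\eta\}$ with a decreasing event. The FKG inequality for the measure conditioned on $\pi\subseteq\eta$, together with Lemma 3.1, gives
$$\mathbb E_{\mathbf z}\big[|\mathscr C(b)|\ \big|\ \gamma=\pi\big]\le5A^2\chi\,|\pi|,$$
where $|\pi|$ is the number of vertices of $\pi$.

For $b\ne b'$ we have $|\gamma|\le2\rho(b,b')$, and $\rho(b,b')$ does not depend on $\eta_b$ or $\eta_{b'}$. By (2.1) and Lemma 3.2, the expectation in (3.3) is therefore at most
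$$5A^2\chi\big(Az\,\delta+2A^2z^2V_z\big)(b'-b)\le10A^4\chi z\,(\delta+V_z/d)(b'-b).$$
Let $\Lambda\uparrow\mathbb Z^d$, and use (3.1) and $\delta+J\le V_z$. We obtain
$$T\le\frac{40A^5}d\,\hat\tau_z(0)\ V_z*V_z*(\delta+V_z/d).$$
Insert this into (3.2). The claim follows from $\tau_z\le V_z$, the symmetry of $\Gamma*\tau_z$, and $\|\Gamma\|_1\le2$. $\square$

## 4 Bootstrap analysis

### 4.1 The bootstrap function

For functions of $k$, let $\|\cdot\|_q$ be the $L^q$-norm with respect to the uniform probability measure $dk$ on the torus $(\mathbb R/2\pi\mathbb Z)^d$. Under this measure, $\hat J(k)=2\sum_i\cos k_i$ is a sum of $d$ independent, bounded, centred variables. Hence
$$\|\hat J\|_{16}\le C\sqrt d.\tag{4.1}$$

Our bootstrap function is
$$f(z)=\|\hat H_z\|_4 .$$
It vanishes at $0$. It is continuous on $[0,z_T)$, because $z\mapsto H_z$ is continuous in $\ell^1$. We measure the error in the expansion by
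$$\epsilon(z)=\hat\tau_z(0)^{-2}\,\|\partial_z\tau_z-\tau_z*\tau_z\|_1 ,$$
which is defined for almost every $z<z_T$. We show that a bound on $f$ makes $\epsilon$ small, and that smallness of $\epsilon$ gives an absolute bound on $f$.

### 4.2 From the bootstrap function to the error

**Proposition 4.1.** *For $z<z_T$, we have $\triangle_z\le C(1+f(z))^4/d$. For almost every such $z$,*
$$\epsilon(z)\le CA^6(1+f(z))^4/d.$$

*Proof.* Write $V_z=J+U$ with $U=\delta+H_z$. Then $\|\hat U\|_4\le1+f(z)$ and $\|\hat V_z\|_4\le C(1+f(z))\sqrt d$.

Pointwise, $V_z^{*3}\le J^{*3}+3\,U*V_z*V_z$. Counting three-step walks gives $J^{*3}\le6d$. Fourier inversion and Hölder's inequality yield
$$V_z^{*3}\le6d+3\|\hat U\|_4\|\hat V_z\|_4^2,\qquad V_z^{*4}\le\|\hat V_z\|_4^4 .$$
This proves the first bound. The second follows from the first, (2.6) and Proposition 3.3. $\square$

### 4.3 From the error to the bootstrap function

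**Proposition 4.2.** *There is an absolute constant $C_0\ge1$ with the following property. If $z_1<z_T$ and $\epsilon(z)\le1/160$ for almost every $z\le z_1$, then $f(z_1)\le C_0$.*

*Proof.* We change variables to $t=t(z)=\int_0^z\hat\tau_s(0)\,ds$, and put
$$t_1=t(z_1),\qquad F_t(k)=\hat\tau_z(k)/\hat\tau_z(0).$$
Then $F_t$ is the Fourier transform of a symmetric probability measure, and $F_0=\hat D$. The hypothesis says that $|\partial_z\hat\tau_z(k)-\hat\tau_z(k)^2|\le\hat\tau_z(0)^2/160$ for every $k$. Applying this at $k$ and at $0$, we find on $[0,t_1]$ that
$$\partial_tF_t\le-F_t(1-F_t)+\tfrac1{80}\quad\text{a.e.},\qquad\hat\tau_z(0)\ge2d\,e^{t/2}.\tag{4.2}$$

*Step 1: Decay at a fixed frequency.* Let $t_0=80$. If $F_t(k)\in[\frac1{32},\frac9{10}]$, then $F_t(1-F_t)\ge\frac1{40}$, so (4.2) gives $\partial_tF_t(k)\le-\frac1{80}$. Consequently,
$$F_t(k)\le\tfrac78\quad\Longrightarrow\quad F_{t'}(k)\le\tfrac1{32}\ \text{ for all }t'\in[t+t_0,\,t_1].\tag{4.3}$$

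*Step 2: The frequencies that have not yet decayed.* For integers $j\ge0$ with $jt_0\le t_1$, let
$$S_j=\{k:F_{jt_0}(k)>\tfrac78\}.$$
The inequality $1-\cos2x\le4(1-\cos x)$ gives $1-F_t(2k)\le4(1-F_t(k))$. So if $k\in S_{j+1}$, then $F_{(j+1)t_0}$ exceeds $\frac12$ at both $k$ and $2k$. By (4.3), both $k$ and $2k$ then lie in $S_j$.

By induction, $k\in S_j$ implies $2^lk\in S_0$ for all $0\le l\le j$. Since $F_0=\hat D$, it follows that
$$\sum_{i=1}^d\sum_{l=0}^j\cos(2^lk_i)>\tfrac78\,d(j+1)\qquad(k\in S_j).\tag{4.4}$$

We estimate the measure of this set by a Riesz product. For $|y|\le1$, we have $e^{\lambda y}\le\cosh\lambda+y\sinh\lambda$. Every non-empty product of distinct factors $\cos(2^lx)$ has mean zero, because its highest frequency exceeds the sum of the others. Hence
$$\int\exp\Big(\lambda\sum_{i=1}^d\sum_{l=0}^j\cos(2^lk_i)\Big)dk\le(\cosh\lambda)^{d(j+1)}\le e^{\lambda^2d(j+1)/2}.$$
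Markov's inequality with $\lambda=7/8$ and (4.4) show that $S_j$ has measure at most $e^{-d(j+1)/3}$.

*Step 3: The bound on $f$.* Let $N(k)$ be the least $j\geq0$ such that $jt_0>t_1$ or $k\notin S_j$. By Step 2, the set $\{N\ge n\}$ has measure at most $e^{-dn/3}$. By (4.3) and $F_t\le1$, for $z\le z_1$ and $t=t(z)$,
$$\int_0^z\hat\tau_s(k)\,ds=\int_0^tF_{t'}(k)\,dt'\le(N(k)+1)\,t_0+\frac t{32}.$$
The definition of $L_z$ gives $\hat L_z=\hat J\exp(2a\int_0^z\hat\tau_s\,ds)$. Since $a\le2$, we obtain
$$\hat L_z(k)^2\le\hat J(k)^2\,e^{8(N(k)+1)t_0}\,e^{t/4}.$$
For $d\ge384\,t_0$, the integral $\int e^{64(N+1)t_0}\,dk$ is bounded by an absolute constant. Hölder's inequality and (4.1) then give $\|\hat L_z^2\|_4\le Cd\,e^{t/4}$.

Finally, $dz=dt/\hat\tau_z(0)$. So by Minkowski's inequality and (4.2),
$$f(z_1)\le2a\int_0^{t_1}Cd\,e^{t/4}\,\frac{dt}{2d\,e^{t/2}}\le C_0.\qquad\square$$

### 4.4 Closing the bootstrap

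**Proposition 4.3.** *The assertions of Theorem 1.1 hold with $z_T$ in place of $z_c$.*

*Proof.* We have $A^6/d\le d^{-1/25}$. By Proposition 4.1, we can choose $d_0$ so large that $f(z)\le2C_0$ implies $\epsilon(z)\le1/160$ for almost every $z$.

Suppose that $f$ reaches the value $2C_0$ on $[0,z_T)$, and let $z_1$ be the first point where it does. Proposition 4.2 gives $f(z_1)\le C_0$, a contradiction. Hence $f\le2C_0$ on $[0,z_T)$. By Proposition 4.1, on this interval $\triangle_z\le C/d$, and $\epsilon(z)\le\varepsilon=CA^6/d$ almost everywhere.

It follows that $|\partial_z(1/\hat\tau_z(0))+1|\le\varepsilon$ almost everywhere on $[0,z_T)$. Since $\hat\tau_0(0)=2d$, we get $(1-\varepsilon)z_T\le1/(2d)$, and so $z_T<1/d$. The continuous function $1/\hat\tau_z(0)$ therefore vanishes at $z_T$. Integrating from $z$ to $z_T$ gives (1.2).

For $z<z_T$, Lemma 3.2 gives $z^2\tau_z^{*3}\le\triangle_z\le C/d$. The function $z\mapsto\tau_z(x)$ is a supremum of continuous non-decreasing functions, so it is left-continuous. The bound extends to $z_T$ by monotone convergence. $\square$

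## 5 Critical exponents and the critical curve

In Sections 5.1 and 5.2, the positive constants $c$ and $C$ may depend on $d$, but not on $\beta$. We take $z\in[z_T/2,1/d]$, and note that $z_T\in[\frac1{3d},\frac2{3d}]$. By (3.1) and Proposition 4.3,
$$\chi(z)\asymp(z_T-z)^{-1}\qquad(z<z_T).\tag{5.1}$$
Let
$$\psi_n(z)=\mathbb P_z(|\mathscr C|\ge n),\qquad\Sigma_n(z)=\sum_{j=1}^n\psi_j(z)=\mathbb E_z[|\mathscr C|\wedge n].$$
A superscript $\Lambda$ refers to the environment $z\mathbf 1_\Lambda$, where $0\in\Lambda$.

### 5.1 Upper bounds

The following argument adapts an inequality of O'Donnell and Servedio [OS]. For its use in percolation, see [DM, Hu2].

**Lemma 5.1.** *For $z\le z'$, we have $\Sigma_n(z')\le e^{C\sqrt n(z'-z)}\,\Sigma_n(z)$.*

*Proof.* Let $\varphi=|\mathscr C|\wedge n$. Explore the cluster, starting with the origin as the only site found. At each step, reveal the first unrevealed site of $\Lambda\setminus\{0\}$ adjacent to a found site, and count it as found if it is occupied. Stop when $n$ sites have been found or nothing is left to reveal.

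Let $v_1,\dots,v_N$ be the revealed sites and $(\mathcal F_i)$ the associated filtration. The exploration determines $\varphi$, so $\nabla_v\varphi=0$ unless $v$ is revealed. Also, $N\le2d\varphi$. The martingale increments
$$\xi_i=\mathbf 1\{i\le N\}\big(\eta_{v_i}-\mathbb E^\Lambda[\eta_{v_i}\mid\mathcal F_{i-1}]\big)$$
satisfy $\mathbb E^\Lambda(\sum_i\xi_i)^2\le2d\,\Sigma_n^\Lambda$.

Given $\mathcal F_{i-1}$, the unrevealed sites of $\Lambda$ carry an environment with entries at least $z$. Applying Lemma 2.1(c) to these environments, and then the Cauchy–Schwarz inequality, gives
$$\sum_{v\in\Lambda}I_v(\varphi)=\mathbb E^\Lambda\sum_{i\le N}\mathbf 1\{\eta_{v_i}=0\}\nabla_{v_i}\varphi\le\frac{1+z}z\,\mathbb E^\Lambda\Big[\varphi\sum_i\xi_i\Big]\le C\sqrt{n\Sigma^\Lambda_n}\,\sqrt{\Sigma_n^\Lambda}.$$
Lemma 2.1(b) now yields $\partial_z\Sigma_n^\Lambda\le C\sqrt n\,\Sigma_n^\Lambda$. Integrate, and let $\Lambda\uparrow\mathbb Z^d$. $\square$

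For large $n$, apply the lemma between $z_T-n^{-1/2}$ and $z_T+n^{-1/2}$, and use $\Sigma_n\le\chi$ and (5.1). After enlarging $C$ to cover small $n$, we obtain
$$n\psi_n(z)\le\Sigma_n(z)\le C\sqrt n\qquad\text{for }z\le z_T+n^{-1/2}.\tag{5.2}$$
In particular, $\theta(z_T)=0$. Choosing $n=\lfloor(z-z_T)^{-2}\rfloor$ gives $\theta(z)\le C(z-z_T)$ for $z>z_T$.

### 5.2 Lower bounds

We use the two-function OSSS inequality for monotonic measures [Hu1, Section 2], which extends [DRT]. In our setting it reads as follows. Let $\mu$ be a strictly positive measure on $\{0,1\}^\Lambda$ satisfying the FKG lattice condition. Let $\varphi$ and $g$ take values in $\{0,1\}$, with $\varphi$ increasing. If a decision tree computes $g$ and reveals each site $v$ with probability $\delta_v$, then
$$\mathrm{Cov}_\mu(\varphi,g)\le\sum_v\delta_v\,\mathrm{Cov}_\mu(\varphi,\eta_v).\tag{5.3}$$
The next lemma is the site version of a differential inequality from [Hu1].

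**Lemma 5.2.** $\ \partial_z\psi_n^\Lambda\ge(cn/\Sigma_n-C)\,\psi_n^\Lambda$.

*Proof.* Let $\mathcal G$ contain each site of $\Lambda$ with probability $1-e^{-1/n}$, independently of everything else. For fixed $\mathcal G$, apply (5.3) to $\varphi=\mathbf 1\{|\mathscr C|\ge n\}$ and $g=\mathbf 1\{\mathscr C\cap\mathcal G\ne\varnothing\}$. We compute $g$ by revealing $\langle\mathscr C(\mathcal G)\rangle\cap\Lambda$.

A site $v$ is revealed only if $\langle\mathscr C(v)\rangle$ meets $\mathcal G$. Averaged over $\mathcal G$, this has probability at most $(2d+1)\Sigma_n/n$. The average of $g$ over $\mathcal G$ is $1-e^{-|\mathscr C|/n}$, whose expectation is at most $\Sigma_n/n$. Hence
$$\psi_n^\Lambda\Big(1-e^{-1}-\frac{\Sigma_n}n\Big)\le\mathrm{Cov}\big(\varphi,1-e^{-|\mathscr C|/n}\big)\le(2d+1)\frac{\Sigma_n}n\,z\,\partial_z\psi_n^\Lambda.\qquad\square$$

*Proof of Theorems 1.1 and 1.2.* Let $z=z_T-s$, with $s>0$ small. Integrating Lemma 5.2 and using (5.2) gives
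$$\psi_n(z)\le C\psi_n(z_T)\,e^{-cs\sqrt n}\le Cn^{-1/2}e^{-cs\sqrt n}.\tag{5.4}$$
Summing against $mn^{m-1}$ shows that $\mathbb E_z|\mathscr C|^m\le C_ms^{1-2m}$.

Let $n_0=\lceil c_0s^{-2}\rceil$. If the constant $c_0$ is small enough, then (5.1) and (5.2) give $\Sigma_{n_0}(z)\le\chi(z)/2$ for all small $s$. Therefore
$$\frac cs\le\sum_{n>n_0}\psi_n(z)\le Cs^{-2}\,\psi_{n_0}(z_T),$$
where the second inequality comes from (5.4). The first inequality gives
$$\mathbb E_z|\mathscr C|^m\ge n_0^{m-1}c/s\ge c_ms^{1-2m}.$$
The two together give $\psi_{n_0}(z_T)\ge cn_0^{-1/2}$. Every large integer occurs as $n_0$, so by (5.2) we have $\psi_n(z_T)\asymp n^{-1/2}$.

Now let $z>z_T$. We use the logarithmic averaging of [DRT]. Put
$$\Theta_N=\frac1{\log N}\sum_{n\le N}\frac{\psi_n}n,$$
which converges to $\theta$ as $N\to\infty$. For $n\ge2$, we have $\psi_n/\Sigma_n\ge\psi_n/(2\Sigma_{n-1})\ge\frac12\log(\Sigma_n/\Sigma_{n-1})$. Moreover, $\Sigma_N\ge c\sqrt N$ on $[z_T,z]$. On this interval it follows that
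$$\sum_{n\le N}\psi_n/\Sigma_n\ge\tfrac14\log N-C.$$
Integrate Lemma 5.2 over $[z_T,z]$ and let $\Lambda\uparrow\mathbb Z^d$. Then divide by $n\log N$, sum over $n\le N$, and let $N\to\infty$. The result is
$$\theta(z)\ge(c-C\theta(z))(z-z_T),$$
so that $\theta(z)\ge c(z-z_T)$.

Thus $\theta$ vanishes at $z_T$ and is positive above it, which means that $z_T=z_c$. Theorem 1.1 now follows from Proposition 4.3. Theorem 1.2 follows from the estimates of this section, since $|z-z_c|\asymp|h-h_c|$ near the threshold. $\square$

### 5.3 The critical curve

*Proof of Theorem 1.3.* Let $\mathbf z=z\mathbf 1_\Lambda$ and $\varphi=\mathbf 1\{0\leftrightarrow x\}$. Then $\partial_\kappa\mathbb E_{\mathbf z}\varphi=\mathrm{Cov}(e(\eta),\varphi)$. We apply (2.2) and (2.3) with $\psi=e(\eta)$, and use
$$e(\eta_t^+)-e(\eta_t^-)\le\sum_{w\in\eta_t^+\setminus\eta_t^-}n_w(\eta_t^+).$$

Consider first the disagreement at $v$ before the first update of $v$. It lasts for a mean time of one. At any time in this period, a neighbour of $v$ is occupied only if it was occupied initially, or if its latest uniform variable was below $A/d$. So this period contributes at most $n_v(\eta)+2A$ to $\nabla_vg$.

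All other disagreements have total expected duration at most $\|\Gamma\|_1-1\le2\alpha$. They contribute at most $2d\cdot2\alpha=4A^3$. Hence $\nabla_vg\le n_v+6A^3$. Lemma 2.2 and Lemma 2.1(c) now give
$$0\le\partial_\kappa\mathbb E_{\mathbf z}\varphi\le10A^4z\sum_{v\in\Lambda}I_v(\varphi)\le Mz\,\partial_z\mathbb E_{\mathbf z}\varphi,\qquad M=20\,d^{16/25}.$$

Connection probabilities are therefore non-increasing along the curves $s\mapsto(\kappa+s,ze^{-Ms})$, and non-decreasing in $\kappa$ at fixed $z$. This remains true as $\Lambda\uparrow\mathbb Z^d$. Since $z_c=z_T$, we obtain
$$e^{-4M(\beta'-\beta)}z_c(\beta)\le z_c(\beta')\le z_c(\beta).$$
The theorem follows from $h_c=2d\beta+\frac12\log z_c$, because $2M\le d$ for large $d$. $\square$
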